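\documentclass{amsart}
\usepackage[scale=0.75]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Coro}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Eg}[Th]{Example}
\newtheorem{Rmk}[Th]{Remark}
\def\sP{\mathsf{P}}\def\sQ{\mathsf{Q}}\def\F{\mathsf{F}}\def\R{\mathsf{R}}
\def\bS{\mathbf{S}}\def\bU{\mathbf{U}}
\def\B{\mathcal{B}}\def\X{\mathcal{X}}\def\Y{\mathcal{Y}}\def\cO{\mathcal{O}}
\def\PP{\mathbb{P}}\def\KK{\mathbb{K}}\def\Mb{\overline{\mathcal{M}}}
\def\la{\lambda}\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\ka{\kappa}
\def\id{\mathsf{id}}\def\Wa{W_{\mathrm{af}}}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\Ell}{Ell}\DeclareMathOperator{\el}{ell}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\Mor}{Mor}
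\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Quantum Elliptic Schubert Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a quantum deformation of equivariant elliptic Schubert calculus on the flag manifold $G/B$ of arbitrary type, and we determine its structure constants. These constants are elliptic genera of spaces of stable maps, in which the boundary divisors are weighted by the dynamical parameters. We prove that they define an associative product, which degenerates to quantum $K$-theory. Multiplication by Seidel elements is given by the elliptic Billey-type formula of Lenart, Xiong and Zhong, taken in the affine Weyl group. We deduce an elliptic analogue of the ``quantum equals affine'' theorems of Peterson, Lam--Shimozono and Kato: the elliptic homology of the affine Grassmannian embeds in the quantum ring, and Schubert classes go to Schubert classes.
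\end{abstract}
\maketitle

\section{Introduction}

Schubert calculus on a flag manifold $G/B$ has three levels: cohomology, $K$-theory, and elliptic cohomology. The first two have quantum deformations, whose structure constants count rational curves meeting three Schubert varieties \cite{FP,Gi2,Lee}. Both deformations are governed by the affine Grassmannian. In cohomology this is the theorem of Peterson \cite{Pet} and Lam--Shimozono \cite{LS}. In $K$-theory it was conjectured in \cite{LLMS} and proved by Kato \cite{Kat}; see also \cite{CL}.

At the elliptic level, Schubert classes were constructed by Rim\'anyi, Weber and Kumar \cite{RW,KRW} from the Borisov--Libgober class \cite{BL1}. Like the stable envelopes of \cite{AO}, they depend on a \emph{dynamical parameter}. Lenart, Xiong and Zhong \cite{LXZ} found a Billey-type formula and a pipe dream model for them. In this paper we construct the quantum deformation of this calculus, and we prove that it is again governed by the affine Grassmannian.

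The first difficulty is associativity, which requires expressing the class of a normal crossing divisor through its components. In cohomology one takes a sum. In $K$-theory one uses inclusion-exclusion, at the price of correcting the pairing \cite{Gi2}. For other formal group laws the normal bundles of the strata enter as well \cite{CG}. Our starting observation is that dynamical parameters remove this difficulty. If they are also used to weight the boundary of the space of stable maps, then associativity becomes the residue theorem on the elliptic curve, and the pairing needs no correction.

We now state the results. Let $\bS_w(\la)$ and $\bS^w(\la)$ be the elliptic classes of the Schubert variety and of the opposite Schubert variety, with dynamical parameter $\la\in\mathfrak t^*$ (Section \ref{sec:Sch}). Besides the usual variable $\hbar$ there is a new variable $\ka$, the \emph{level}. A boundary divisor of $\Mb_{0,3}(G/B,d)$ parametrizes curves with a tail of some degree $\be$, which carries at most one marked point. Given $\la_1,\la_2,\la_3$, we assign to it the weight
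\begin{equation}\label{eq:weights}
\begin{cases}
\<\la_i,\be\>+\tfrac{\ka}{2}(\be,\be),&\text{if the tail carries the $i$-th marked point},\\[2pt]
(\<\rho,\be\>-1)\hbar+\tfrac{\ka}{2}(\be,\be),&\text{if the tail is unmarked}.
\end{cases}
\end{equation}
Let $\<\varphi_1,\varphi_2,\varphi_3\>_d^{\la_1,\la_2,\la_3}$ be the orbifold elliptic genus with these weights and with insertions $\ev_i^*\varphi_i$. Write $d^*=(d,\cdot)\in\mathfrak t^*$, let $\zeta^d$ be the Novikov variables, and put
\begin{equation}\label{eq:product}
\bS_u(\la)*\bS_v(\mu)=\sum_{w,d}N_{u,v}^{w,d}(\la,\mu)\,\zeta^d\,\bS_w(\nu_d),
\qquad\text{where }
\left\{\begin{aligned}
\nu_d&=\la+\mu-\hbar\rho+\ka d^*,\\
N_{u,v}^{w,d}(\la,\mu)&=\<\bS_u(\la),\bS_v(\mu),\bS^w(-\nu_d)\>_d^{\la,\mu,-\nu_d}.
\end{aligned}\right.
\end{equation}

\begin{Th}[Theorems \ref{th:assoc}, \ref{th:unit} and \ref{th:K}]
The product \eqref{eq:product} is commutative and associative, with unit $\bS_{w_\circ}(\hbar\rho)$. Its degree zero part is the ordinary product of elliptic Schubert classes. The structure constants of the equivariant quantum $K$-theory of $G/B$ are limits of the $N_{u,v}^{w,d}$ as the elliptic curve degenerates.
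\end{Th}

For an element $x=w\tau_\ga$ of the affine Weyl group, put $\bS_x(\la)=\zeta^\ga\,\bS_w(\la+\ka\ga^*)$. We write $\widehat\bS_x(\la)$ for its rescaling \eqref{eq:rescale}. The functions $\sP,\sQ$ of \cite{LXZ} and the notation $\la_b$ for an affine root $b$ are explained in Section \ref{sec:prelim}.

\begin{Th}[Theorem \ref{th:Billey}]\label{th:B}
There are elements $\bU_\ga$ of the quantum ring, indexed by the coroot lattice, with $\bU_\ga*\bU_{\ga'}=\bU_{\ga+\ga'}$ and with the following property. For any word $\tau_\ga=s_{i_1}\cdots s_{i_\ell}$,
\begin{equation}\label{eq:Billey}
\bU_\ga*\widehat\bS_x(\la)=\sum_{J\subseteq\{1,\dots,\ell\}}
\widehat\bS_{s_{i_1}^{\epsilon_1}\cdots s_{i_\ell}^{\epsilon_\ell}x}(\la)
\prod_{j=1}^\ell\begin{cases}\sQ(\la_{b_j},z_{\be_j}),&j\in J,\\ \sP(\la_{b_j},z_{\be_j}),&j\notin J.\end{cases}
\end{equation}
Here $\epsilon_j=1$ for $j\in J$ and $\epsilon_j=0$ otherwise, $\be_j=s_{i_1}\cdots s_{i_{j-1}}\al_{i_j}$, and $b_j=x^{-1}s_{i_\ell}^{\epsilon_\ell}\cdots s_{i_{j+1}}^{\epsilon_{j+1}}\al_{i_j}$.
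\end{Th}

Finally, let $\Xi_x$ be the elliptic class of the Schubert variety in the affine Grassmannian indexed by a minimal coset representative $x$. It is given by the subword formula \eqref{eq:Xi}.

\begin{Th}[Theorem \ref{th:Peterson} and Corollary \ref{coro:all}]
The map $\Xi_x\mapsto\bS_{xw_\circ}(\hbar\rho)$ is an injective homomorphism from the Pontryagin ring of the affine Grassmannian to the quantum ring. The Pontryagin structure constants determine all the functions $N_{u,v}^{w,d}(\la,\mu)$.
\end{Th}

The elements $\bU_\ga$ are the analogues of the Seidel elements \cite{Sei}. Products of dynamical $R$-matrices like \eqref{eq:Billey} appear in the elliptic qKZB equations \cite{FTV}. So Theorem \ref{th:B} is an elliptic counterpart of the relation between quantum multiplication and $R$-matrices in \cite{MO}; for the quantum cohomology of $T^*(G/P)$, see also \cite{CCCL}. An algebraic Peterson subalgebra for arbitrary formal group laws, with neither dynamical parameters nor curve counts, is studied in \cite{XZZ}. A different approach to quantum elliptic cohomology, through virtual elliptic genera, has been announced by Bouaziz, Huq-Kuruvilla and Lee.

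As in \cite{Pet,Kat}, the proof of the last two theorems uses the copies of $\operatorname{SL}_2$ in the loop group, which act on spaces of rational curves. The affine copy changes the degree of a curve and does not act on stable maps. We therefore show that the weights \eqref{eq:weights} come from a pluricanonical form and a function, both determinants of cohomology, which are compatible with every such copy. Their orders along the boundary match those found by Braverman and Finkelberg \cite{BF} for zastava spaces. Birational invariance of the elliptic genus then allows us to change the compactification.

Section \ref{sec:prelim} fixes notation. Section \ref{sec:genera} treats elliptic genera of orbifolds and recalls the Schubert classes. In Section \ref{sec:product} we define the product and prove associativity. Section \ref{sec:loops} gives the second description of the weights. The Billey-type formula is proved in Section \ref{sec:Billey}, and the Peterson-type theorem in Section \ref{sec:Peterson}. Appendix \ref{sec:K} contains the limit to quantum $K$-theory.

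\section{Preliminaries}\label{sec:prelim}

\subsection{Elliptic functions}
Fix $0<|q|<1$, and put
$$\theta(x)=(e^{x/2}-e^{-x/2})\prod_{n>0}(1-q^ne^x)(1-q^ne^{-x}),\qquad
\F(x,y)=\frac{\theta(x+y)\theta'(0)}{\theta(x)\theta(y)}.$$
This is the theta function of \cite{LXZ} with its argument rescaled by $2\pi i$. Its zeros form the lattice $\Lambda=2\pi i\mathbb Z+\mathbb Z\log q$. The function $\F$ is symmetric, has residue $1$ at $x=0$, and satisfies
\begin{equation}\label{eq:F}
\F(-x,-y)=-\F(x,y),\qquad \F(x+2\pi i,y)=\F(x,y),\qquad \F(x+\log q,y)=e^{-y}\F(x,y).
\end{equation}
The two functions of \cite{LXZ} are
$$\sP(x,y)=\F(y,-x)/\F(y,\hbar),\qquad \sQ(x,y)=\F(x,\hbar)/\F(y,\hbar).$$

\subsection{Root systems}
Let $G$ be a simply connected simple complex group of rank $r$, let $B=TU$ be a Borel subgroup, and let $\B=G/B$. We write $\Phi$ for the roots, $\al_j$ for the simple roots, $\omega_j$ for the fundamental weights, $\rho=\sum\omega_j$, $\vartheta$ for the highest root, and $w_\circ$ for the longest element of the Weyl group $W$. The coroot lattice $\check Q=H_2(\B,\mathbb Z)$ has the effective cone $\check Q_+$ and the invariant form with $(\vartheta^\vee,\vartheta^\vee)=2$. The dual Coxeter number $h^\vee$ satisfies
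\begin{equation}\label{eq:h}
\<\rho,\vartheta^\vee\>=h^\vee-1,\qquad \sum_{\al>0}\<\al,\be\>^2=h^\vee(\be,\be)\quad\text{for }\be\in\check Q.
\end{equation}

Let $\delta$ be the null root and $\al_0=\delta-\vartheta$. The affine Weyl group $\Wa$ consists of the elements $x=w\tau_\ga$ with $w\in W$ and $\ga\in\check Q$, where $\tau_\ga(\chi)=\chi+\<\chi,\ga\>\delta$. Thus $s_0=s_\vartheta\tau_{\vartheta^\vee}$. We write $\bar x=w$. For a real affine root $b=\al+n\delta$ and $\la\in\mathfrak t^*$, put
$$\bar b=\al,\qquad z_b=z_\al,\qquad \la_b=\<\la,\al^\vee\>-\tfrac{n\ka}{2}(\al^\vee,\al^\vee).$$
Here $z_\al\in H^2_T(\mathrm{pt})$ is the equivariant parameter. Note that $\la_b$ is a linear function of the affine coroot $b^\vee$.

Equivariant cohomology has complex coefficients and is completed with respect to the degree. Let $\KK$ be the fraction field of $H_T(\mathrm{pt})$.

\section{Elliptic Genera and Schubert Classes}\label{sec:genera}\subsection{Weighted models}
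A \emph{model} is a smooth proper Deligne--Mumford stack $\X$ with a $T$-action, with projective coarse space and trivial generic stabilizers, together with a $T$-stable simple normal crossing divisor $D=\sum D_k$. It is \emph{weighted} if each $D_k$ carries a linear form $a_k$ in some parameters, which include $\hbar$. The \emph{weight function} assigns to a divisorial valuation $v$ the linear form
\begin{equation}\label{eq:wf}
a(v)=\hbar\,A_{\X,D}(v)+\sum_ka_k\,v(D_k),
\end{equation}
where $A_{\X,D}\geq0$ is the log discrepancy. This also makes sense if the normal crossings are not simple. If $\hbar$ and all $a_k$ are positive at some real value of the parameters, then so is each $a(v)$. We then call the weights \emph{positive}.

Let $\X^{(2)}$ be the stack of points of $\X$ with two commuting automorphisms. Suppose that on one of its components the automorphisms act on a line bundle $L$ by $e^{2\pi im}$ and $e^{2\pi im'}$. Put
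$$\F(L,a)=e^{m'a}\,\F\big(c_1(L)+2\pi im+m'\log q,\,a\big).$$
By \eqref{eq:F}, this does not depend on the choice of $m$ and $m'$. We extend it multiplicatively to vector bundles. Following \cite{BL1,BL2,DLM}, for nonzero weights we define
\begin{equation}\label{eq:ell}
\el(\X)=e(T\X^{(2)})\,\F(T\X,\hbar)\prod_k\frac{\F(\cO(D_k),a_k)}{\F(\cO(D_k),\hbar)},
\qquad \Ell(\X;\varphi)=\int_{\X^{(2)}}\el(\X)\,\varphi .
\end{equation}
The Euler class cancels the poles coming from the invariant part of $T\X$. The class $\varphi$ is always pulled back from a projective $T$-variety. The coefficients of the power series $\Ell(\X;\varphi)$ are meromorphic in the parameters. Poles occur only where some $a_k\in\Lambda$ or where $\hbar\in\mathbb Q\Lambda$.

For global quotients by finite groups, the next statement is due to Borisov--Libgober \cite{BL2} and Waelder \cite{Wae}. We need it for spaces of stable maps, so we include a proof.

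\begin{Prop}\label{prop:bir}
Let $\X_1,\X_2$ be weighted models which are equivariantly birational over a projective $T$-variety $Z$. Assume that they have the same weight function, and that none of its values is the zero form. Then $\Ell(\X_1;\varphi)=\Ell(\X_2;\varphi)$ for $\varphi\in H_T(Z)$.
\end{Prop}
\begin{proof}
Consider two operations along a smooth invariant center $C$ having normal crossings with $D$: the blow-up, for which we put $n=1$, and the $n$-th root construction when $C$ is a divisor. By functorial destackification \cite{Ber,BR}, a sequence of these operations turns any model into an iterated root stack over a model which is a variety. By equivariant resolution and weak factorization \cite{AKMW}, two birational models which are varieties are joined by such blow-ups and their inverses, over $Z$. So it suffices to treat one operation $\X'\to\X$.

Let $N_j$ be the Chern roots of the normal bundle $N$ of $C$. Give $N_j$ the weight $a_j$ of the corresponding divisor if it comes from a component of $D$ containing $C$, and the weight $a_j=\hbar$ otherwise. The exceptional divisor $E$ has weight $a_E=n\sum a_j$. On a component of $C^{(2)}$, consider
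$$\Psi(s)=\F(-s,a_E)\prod_j\F(N_j+ns,a_j),$$
where $ns$ is added to the first Chern class. This is an elliptic function of $s$, by \eqref{eq:F}. Its poles lie at $0$ and at the torsion points $s_0$ for which the shift by $ns_0$ untwists an eigenbundle $N_{s_0}\subseteq N$. The pullback of $\el(\X)$ changes into $\el(\X')$ through the formal identity
$$T\X'=T\X+N(-nE)-N+\cO(E)-\cO.$$

For $s_0\neq0$, the weighted projective bundle of $N_{s_0}$, with all weights $n$, is a component of $\X'^{(2)}$. Its hyperplane class is $s=-E$, and integration along its fibers is the residue against $ds/e(N_{s_0}+ns)$. So it contributes $\int_{C^{(2)}}\el(C)\,\varphi\operatorname{Res}_{s_0}\Psi$.

The remaining components of $\X'^{(2)}$ are obtained by applying the same operation to $\X^{(2)}$ along $C^{(2)}$, whose normal bundle is $N_0$. If $N_0\ne0$, the integrand changes by a multiple of $E$, and the same fiber integration shows that the integral changes by $\int_{C^{(2)}}\el(C)\,\varphi\operatorname{Res}_0\Psi$. If $N_0=0$, the component disappears, and the same expression is minus its contribution. The residues of $\Psi$ add up to zero, so the genus does not change.
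\end{proof}

\subsection{Fiber products and degenerations}

\begin{Lemma}\label{lem:fiber}
Let $p_i:\X_i\to Z$, $i=1,2$, be equivariant maps from weighted models to a smooth projective variety. Assume that the strata of $\X_1^{(2)}$ are transversal to those of $\X_2^{(2)}$. Then $\X_1\times_Z\X_2$ is a weighted model, and
$$\Ell(\X_1\times_Z\X_2;\varphi_1\varphi_2)=
\Ell\Big(\X_1;\ \varphi_1\cdot p_1^*\frac{p_{2*}(\el(\X_2)\varphi_2)}{\el(Z)}\Big).$$
\end{Lemma}
\begin{proof}
The fiber product has tangent class $T\X_1+T\X_2-TZ$, and its stack of commuting pairs is $\X_1^{(2)}\times_Z\X_2^{(2)}$. Apply base change.
\end{proof}

The next lemma replaces the inclusion-exclusion formula of $K$-theory.

\begin{Lemma}\label{lem:deg}
Let $p:\X\to\PP^1$ be a $T$-invariant map from a weighted model. Assume that the fibers $p^{-1}(0)=\sum E_k$ and $p^{-1}(\infty)=E$ are reduced, that $E$ and the $E_k$ are smooth, and that $D+E+\sum E_k$ has simple normal crossings. Let $b_k$ be pairwise distinct linear forms. Restrict the weights of $D$ to $E$ and to each $E_k$, and give $E_k\cap E_l\subset E_k$ the weight $b_l-b_k$. Then
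$$\Ell(E;\varphi)=\sum_k\Ell(E_k;\varphi).$$
\end{Lemma}
\begin{proof}
By \eqref{eq:ell}, the residue of $\Ell(\X;\varphi)$ at $a_k=0$ is $\Ell(D_k;\varphi)$. Indeed, the remaining factor $1/\F(\cO(D_k),\hbar)$ removes the normal direction. On a component where this direction is not twisted, it also supplies the class of $D_k^{(2)}$.

Now add $E_k$ to the boundary with weight $b_k-s$, and add $E$ with weight $b+s$, where $b$ and $s$ are new variables. The line bundle $\cO(\sum E_k-E)$ is equivariantly trivial. Hence the resulting genus is an elliptic function of $s$, by \eqref{eq:F}. Its poles are simple and lie at $s=b_k$ and $s=-b$. The residues are $-\Ell(E_k;\varphi)$ and $\Ell(E;\varphi)$.
\end{proof}

\subsection{Elliptic Schubert classes}\label{sec:Sch}
Put $H=H_T(\B)\otimes\KK$, with the pairing $(\varphi,\psi)=\int_\B\el(\B)\varphi\psi$. Let $p:Z_w\to\B$ be a Bott--Samelson resolution of the closure of $BwB/B$. Let $c_j$ be the Pl\"ucker coordinate of weight $w\omega_j$, and write formally $c^\la=\prod_j c_j^{\<\la,\al_j^\vee\>}$. We weight each component of $\partial Z_w$ by the order of $c^\la$ along it. For the word $s_{i_1}\cdots s_{i_\ell}$, the $j$-th component gets the weight $\<\la,s_{i_\ell}\cdots s_{i_{j+1}}\al_{i_j}^\vee\>$. Define
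$$\bS_w(\la)=p_*\el(Z_w)/\el(\B),$$
and define $\bS^w(\la)$ in the same way from the cell $B^-wB/B$.

These are the classes of \cite{RW,KRW} divided by $\el(\B)$. We recall their properties, which hold for any reductive group. First, we have $K_{Z_w}+\partial Z_w=-p^*\cO(\rho)$ by \cite[Section 2.2]{Bri}, so that
\begin{equation}\label{eq:Ram}
2(K_{Z_w}+\partial Z_w)-p^*K_\B\ \text{ is trivial.}
\end{equation}
In particular $\bS_{w_\circ}(\hbar\rho)=1$, by Proposition \ref{prop:bir}. Second, for $s_iw>w$ and the left action of $W$ on $H$, we have the recursion \cite[Theorem 1.3]{RW}
\begin{equation}\label{eq:rec}
\bS_{s_iw}(\la)=\F(z_{\al_i},\hbar)\,s_i\bS_w(\la)+\F(-z_{\al_i},\la_{w^{-1}\al_i})\,\bS_w(\la).
\end{equation}
Third, the class $\mathbf E_w$ of \cite{LXZ} equals $\bS^w(-\la)\prod_{\al>0,\,w\al<0}\F(\la_\al,\hbar)$. Indeed, the two agree for $w=w_\circ$, and the opposite version of \eqref{eq:rec} is the left recursion of \cite[Proposition 3.7]{LXZ}. So \cite[Corollary B.2]{LXZ} reads
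\begin{equation}\label{eq:dual}
(\bS_u(\la),\bS^w(-\la))=\delta^{\mathsf{Kr}}_{u,w}.
\end{equation}

\section{The Quantum Product}\label{sec:product}

\subsection{Elliptic Gromov--Witten invariants}
The stack $\Mb_{0,n}(\B,d)$ is smooth and proper, with projective coarse space and normal crossing boundary \cite{FP}. Only the divisors of unmarked tails can cross themselves. To obtain a model, we blow up the strata of their union in the order of increasing dimension, and we weight the new divisors by \eqref{eq:wf}. The new weights are sums of unmarked weights. This modification is understood from now on.

\begin{Def}
We put $\<\varphi_1,\varphi_2,\varphi_3\>_d^{\la_1,\la_2,\la_3}=\Ell\big(\Mb_{0,3}(\B,d);\prod\ev_i^*\varphi_i\big)$, with the weights \eqref{eq:weights}. We define invariants with four insertions in the same way, using the fiber of $\Mb_{0,4}(\B,d)$ over a fixed point of $M_{0,4}$.
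\end{Def}

Both spaces compactify the variety $\Mor_d$ of maps $\PP^1\to\B$ of degree $d$. Their weights are positive, as one sees by taking $\hbar,\ka>0$ and all $\la_i$ strictly dominant.

To form a ring we need a set of parameters which avoids all poles. Fix numbers $\hbar,\ka$ and a subgroup $\mathfrak A\subset\mathfrak t^*$ containing all $\ka\ga^*$. Assume that $\ka\notin\mathbb Q\Lambda$, and that $\hbar$ is not in the $\mathbb Q$-span of $\Lambda$ and $\<\mathfrak A,\check Q\>$. Any finite set of very general dynamical parameters lies in such a coset $\hbar\rho+\mathfrak A$.

For $\la\in\hbar\rho+\mathfrak A$, let $A_\la$ be the space of series $\sum_\ga\zeta^\ga\varphi_\ga$ with $\varphi_\ga\in H$, supported in a translate of $\check Q_+$. We regard $\varphi_\ga$ as carrying the dynamical parameter $\la+\ka\ga^*$. Thus multiplication by $\zeta^\ga$ maps $A_\la$ to $A_{\la-\ka\ga^*}$, and $A_\la$ has the topological basis
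$$\bS_x(\la)=\zeta^\ga\,\bS_w(\la+\ka\ga^*),\qquad x=w\tau_\ga\in\Wa.$$

\begin{Def}
The \emph{quantum ring} is $\bigoplus_\la A_\la$, with the following continuous $\zeta$-bilinear product $A_\la\times A_\mu\to A_{\la+\mu-\hbar\rho}$. For constant series $\varphi\in A_\la$ and $\psi\in A_\mu$, we put $\varphi*\psi=\sum_d\zeta^dm_d$, where
$$(m_d,\chi)=\<\varphi,\psi,\chi\>_d^{\la,\mu,-\nu_d}\quad\text{for all }\chi\in H,\qquad\nu_d=\la+\mu-\hbar\rho+\ka d^*.$$
\end{Def}

By \eqref{eq:dual}, this is the product \eqref{eq:product}. It is commutative, and $m_0=\varphi\psi$.

\subsection{Associativity}

\begin{Th}\label{th:assoc}
Let $\varphi_i\in A_{\la_i}$, $i=1,2,3$, be constant series, and let $\varphi_4\in H$. Put $\la_4=2\hbar\rho-\la_1-\la_2-\la_3-\ka d^*$. The pairing of $\varphi_4$ with the coefficient of $\zeta^d$ in $(\varphi_1*\varphi_2)*\varphi_3$ is
$$\<\varphi_1,\varphi_2,\varphi_3,\varphi_4\>_d^{\la_1,\la_2,\la_3,\la_4}.$$
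The same holds for $\varphi_1*(\varphi_2*\varphi_3)$. In particular, the quantum product is associative.
\end{Th}
\begin{proof}
Let $\la_1,\dots,\la_4,\eta$ be independent at first. The fiber of $\Mb_{0,4}(\B,d)\to\overline M_{0,4}$ over the point $(12|34)$ is the reduced union of the smooth divisors
$$E_e=\Mb_{0,3}(\B,e)\times_\B\Mb_{0,3}(\B,d-e),\qquad 0\le e\le d,$$
where the first factor carries the points $1$ and $2$. We apply Lemma \ref{lem:deg} with
$$b_e=\<\eta,e\>+\tfrac\ka2(e,e).$$

The divisor $E_e$ meets only the components $E_{e\pm\be}$ with $\be>0$. Its intersection with $E_{e-\be}$ is the divisor on which the first factor has a tail of degree $\be$ carrying the gluing point. Its intersection with $E_{e+\be}$ is the corresponding divisor of the second factor. We have
$$b_{e\pm\be}-b_e=\<\pm(\eta+\ka e^*),\be\>+\tfrac\ka2(\be,\be).$$
These are the weights \eqref{eq:weights}, with the parameters $-(\eta+\ka e^*)$ and $\eta+\ka e^*$ on the two sides of the node. All other tails keep their weights. So $E_e$ has the weight function of the fiber product of the two three-pointed models.

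The two genera agree by Proposition \ref{prop:bir}. To apply it, we first give the two sides of the node independent parameters, so that the weights are positive, and we specialize afterwards. The evaluation maps are $G$-equivariant, hence smooth on all strata. By Lemma \ref{lem:fiber}, for dual bases $\chi_k,\chi^k$ of $H$,
$$\<\varphi_1,\varphi_2,\varphi_3,\varphi_4\>_d^{\la_1,\la_2,\la_3,\la_4}=
\sum_{e,k}\<\varphi_1,\varphi_2,\chi^k\>_e^{\la_1,\la_2,-\eta-\ka e^*}\,
\<\chi_k,\varphi_3,\varphi_4\>_{d-e}^{\eta+\ka e^*,\la_3,\la_4}.$$
Taking $\eta=\la_1+\la_2-\hbar\rho$ gives the first assertion. The point $(23|14)$ gives the second.
\end{proof}

\section{Spaces of Loops}\label{sec:loops}

In this section, we describe the weights \eqref{eq:weights} in a way which is compatible with the loop group.

\subsection{The varieties $Y_I$}
Let $V_j$ be the fundamental $G$-modules, and embed $G/U$ in $\bigoplus V_j$ by the highest weight vectors. A \emph{loop} is a morphism $f:\mathbb G_m\to G/U$. It is a tuple of Laurent polynomials $f_j\in V_j[t^{\pm1}]$. The torus $T$ acts on loops from the right, rescaling $f_j$ by $\omega_j$. We call a function of $f$ \emph{homogeneous of degree $\chi$} if it is rescaled by the character $\chi$.

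A loop induces a map $\PP^1\to\B$. We say that $f$ has \emph{type} $(x,y)=(w\tau_\ga,w'\tau_{\ga'})$ if $f_j$ has order $\<\omega_j,\ga\>$ at $0$ and degree $\<\omega_j,\ga'\>$, and the induced map sends $0$ into $BwB/B$ and $\infty$ into $B^-w'B/B$. Give $t$ the weight $\delta$. By the Iwasawa and Bruhat decompositions, $x\omega_j$ and $y\omega_j$ are then the lowest and the highest weights occurring in $f_j$. We denote their coefficients by $c_{0,j}$ and $c_{\infty,j}$.

Let $I\subsetneq\{0,\dots,r\}$. Let $L_I\subset G[t^{\pm1}]$ be the reductive group generated by $T$ and the root subgroups of $\pm\al_i$, $i\in I$. Write $\Phi_I$, $W_I$ and $\B_I$ for its roots, Weyl group and flag manifold, and put $\rho_I=\frac12\sum_{b\in\Phi_I^+}\bar b$. Let $Y_I=Y_I(x,y)$ be the variety of loops whose type lies in $W_Ix\times W_Iy$, modulo $T$. It is locally closed in a product of finite-dimensional projective subspaces of the $\PP(V_j[t^{\pm1}])$. For $I_0=\{1,\dots,r\}$ we have $Y_{I_0}=\Mor_{\ga'-\ga}$.

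Choose a cocharacter $\xi=(\xi_0,N)$ of $T\times\mathbb G_m$ such that $\<\al_i,\xi\>$ is zero for $i\in I$ and positive otherwise. Here $N=\<\delta,\xi\>$. Let $f^0$ and $f^\infty$ be the components of $f$ of lowest and highest $\xi$-weight. The formula $g(s)=\xi_0(s)f(s^N)$ defines a map $g:\PP^1\to\B$, whose values at $0$ and $\infty$ are given by $f^0$ and $f^\infty$. This map is $\mu_N$-equivariant, where $\mu_N$ acts on $\B$ through $\xi_0$.

The centralizer of $\xi_0(\mu_N)$ is the image of $L_I$ under $t\mapsto1$. So the fixed locus of $\mu_N$ in $\B$ is a disjoint union of copies of $\B_I$. An equivariant map $g$ comes from a loop, which is unique up to $T$ and the shifts $f_j\mapsto t^{\<\omega_j,\ga\>}f_j$. The coset $W_Ix$ fixes the shift. Therefore $Y_I$ is a union of components of the $\mu_N$-fixed locus in a space of maps $\PP^1\to\B$. In particular, $Y_I$ is smooth, and
\begin{equation}\label{eq:tangent}
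T_fY_I=H^0(\PP^1,g^*T\B)^{\mu_N},\qquad H^1(\PP^1,g^*T\B)=0.
\end{equation}
The group $L_I$ acts on $Y_I$, and $f^0,f^\infty$ define equivariant maps $\pi_0,\pi_\infty:Y_I\to\B_I$. The type of $f$ is read off from $f^0$ and $f^\infty$. Hence
\begin{equation}\label{eq:cells}
Y_\varnothing(x,y)=\pi_0^{-1}(C_x)\cap\pi_\infty^{-1}(C^y)
\end{equation}
for a Schubert cell $C_x$ and an opposite Schubert cell $C^y$ of $\B_I$.

\subsection{Two determinants}
Let $\mathcal G_I$ be the vector bundle on $\PP^1$ which equals $\mathfrak g\otimes\cO$ over $\mathbb G_m$, and which is generated by the vectors of $\xi$-weight $\geq0$ at $0$ and of $\xi$-weight $\le0$ at $\infty$. It is the $\mu_N$-invariant part of the direct image of $\mathfrak g\otimes\cO$ under $s\mapsto s^N$.

Fix a $B$-stable complete flag in $\mathfrak g$ which contains $\mathfrak b$. Pulling it back by $g$ and taking invariants, we obtain a filtration of $\mathcal G_I$ by subbundles over $\PP^1\times Y_I$. The graded pieces are $r$ trivial bundles and line bundles $\mathcal L_\al$, $\al\in\Phi$. Let $\mathcal T_I$ be the quotient made of the $\mathcal L_\al$ with $\al<0$. By \eqref{eq:tangent}, we have $TY_I=R\Gamma(\mathcal T_I)$.

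A loop $f$ trivializes $\mathcal L_\al$ over $\mathbb G_m$ by the section $e^f_\al=\operatorname{Ad}(f)e_\al$, which is homogeneous of degree $\al$. The monomial $t^ne_\al^f$ is regular at $0$ if and only if $\<x(\al+n\delta),\xi\>\geq0$. It is regular at $\infty$ if and only if $\<y(\al+n\delta),\xi\>\leq0$. Monomials thus give bases of $H^0(\mathcal L_\al)$ and $H^1(\mathcal L_\al)$. We obtain a basis $m_\al$ of $\det R\Gamma(\mathcal L_\al)$, of degree $\chi(\mathcal L_\al)\,\al$. Similarly, the monomials with $\al<0$ and $x(\al+n\delta)\in\Phi_I$ give a basis $\varepsilon_0$ of $\pi_0^*K_{\B_I}^{-1}$. We define $\varepsilon_\infty$ in the same way from $y$.

Let $m$ be a basis of the constant line $\det R\Gamma(\mathcal G_I)$, and put
$$\Theta_I=\frac{m}{\bigotimes_{\al\in\Phi}m_\al},\qquad
\Omega_I=\bigotimes_{\al<0}m_\al^{-1},\qquad
\sigma_I=\Omega_I^2\,\Theta_I^{-1}\,\varepsilon_0\,\varepsilon_\infty .$$
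Then $\Theta_I$ is a nowhere vanishing homogeneous function. The number $\chi(\mathcal L_\al)+\chi(\mathcal L_{-\al})$ counts how many of the two sets $x(\al+\mathbb Z\delta)$ and $y(\al+\mathbb Z\delta)$ meet $\Phi_I$. It follows that $\sigma_I$ has degree zero. So $\sigma_I$ is a nowhere vanishing section of
$$K_{Y_I}^2\otimes\pi_0^*K_{\B_I}^{-1}\otimes\pi_\infty^*K_{\B_I}^{-1}.$$
By construction, $\Theta_I$ and $\sigma_I$ are $L_I$-semi-invariant.

For a cell $C\subset\B_I$, let $\sigma_C$ be a nowhere vanishing section of $K_C^2\otimes K_{\B_I}^{-1}$. It is unique up to a scalar, since $C$ is an affine space.

\begin{Lemma}\label{lem:compare}
On $Y_\varnothing(x,y)$ we have, up to nonzero constants,
$$\Theta_I=\Theta_\varnothing\cdot c_0^{\,2\bar x^{-1}\rho_I}\,c_\infty^{-2\bar y^{-1}\rho_I},\qquad
\sigma_\varnothing=\sigma_I\cdot\pi_0^*\sigma_{C_x}\cdot\pi_\infty^*\sigma_{C^y}.$$
\end{Lemma}
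\begin{proof}
The inclusion $\mathcal G_\varnothing\subset\mathcal G_I$ respects the filtrations. Its cokernel is $\mathfrak l_I/\mathfrak b_I$ at $0$ and $\mathfrak l_I/\mathfrak b_I^-$ at $\infty$. The cokernel of $\mathcal T_\varnothing\subset\mathcal T_I$ consists of the normal spaces to $C_x$ and $C^y$, and the cohomology sequence is the normal sequence of \eqref{eq:cells}.

The graded pieces of the cokernel at $0$ are spanned by the monomials $t^ne_\al^f$ with $x(\al+n\delta)\in\Phi_I^-$. Call these $\al$ \emph{extra}. Their sum is $-2\bar x^{-1}\rho_I$. The filtration of this cokernel and its monomial basis depend only on $f^0$. The same holds at $\infty$, with $y$ and $\Phi_I^+$. Hence each of $\Theta_I/\Theta_\varnothing$ and $\sigma_I/\sigma_\varnothing$ is the product of two nowhere vanishing factors, one depending on $f^0$ and one on $f^\infty$.

Now $f^0$ runs through $C_x\times T$, so the first factor is determined up to a constant by its degree. For $\Theta_I/\Theta_\varnothing$ the degree is $2\bar x^{-1}\rho_I$. For $\sigma_I/\sigma_\varnothing$, note that exactly one root is extra in each pair $\pm\al$ coming from $x^{-1}\Phi_I$. If the extra root $\al$ is negative, then $\Omega^2$, $\Theta^{-1}$ and $\varepsilon_0$ contribute $-2\al+\al+\al=0$. If it is positive, they contribute $0+\al-\al=0$. So this factor is a constant multiple of $\sigma_{C_x}^{-1}$. The argument at $\infty$ is the same.
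\end{proof}

\subsection{The weights revisited}
Fix a finite set of points $p\in\mathbb G_m$. Call a model $\Y$ \emph{good} if $Y_I=\Y\setminus D$, and if $\pi_0$, $\pi_\infty$, the maps $\ev_p$ and the maps to $\PP(V_j[t^{\pm1}])$ extend to $\Y$. By equivariant resolution, there are good models which are $L_I$-varieties.

On a good model, $\Theta_I$ is a rational section of a line bundle pulled back from the projective spaces. We view $\sigma_I$ as a rational section of $K_\Y(D)^2\otimes\pi_0^*K_{\B_I}^{-1}\otimes\pi_\infty^*K_{\B_I}^{-1}$. The coordinates of $f_j^0$ generate an invertible ideal, which defines a divisor $\Gamma_j^0$. Put $\Gamma^0(\la)=\sum_j\<\la,\al_j^\vee\>\Gamma_j^0$. Define $\Gamma^\infty$ and $\Gamma^p$ similarly, from $f^\infty$ and $f(p)$. For parameters $\la,\la',\mu_p\in\mathfrak t^*$, we weight $\Y$ by
\begin{equation}\label{eq:intrinsic}
\sum_ka_kD_k=\frac\hbar2\dv\sigma_I+\frac{\ka}{2h^\vee}\dv\Theta_I
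+\Gamma^0(\la)+\Gamma^\infty(\la')+\sum_p\Gamma^p(\mu_p-\hbar\rho).
\end{equation}
Under a morphism of good models, $\frac12\dv\sigma_I$ changes by the log discrepancies, and the other terms pull back. So the weight function does not depend on the model.

\begin{Prop}\label{prop:weights}
Let $I=I_0$. Place three or four marked points at $0$, $\infty$ and the points $p$, with the parameters $\la$, $\la'$ and $\mu_p$. Then \eqref{eq:weights} and \eqref{eq:intrinsic} define the same weight function on $\Mor_d$.
\end{Prop}
\begin{proof}
The maps to the projective spaces extend to the space of stable maps \cite{Gi1}. So it suffices to compute \eqref{eq:intrinsic} along the divisor of tails of degree $\be$.

Take a general transversal arc $\Delta$ in the stack. The family of curves over it is the blow-up $S$ of $\PP^1\times\Delta$ at a point, and the tail is the exceptional curve $E$. Normalize the $f_j$ to be regular and nonzero at the closed point of $\Delta$. Then $f_j$ vanishes to order $\<\omega_j,\be\>$ along $E$. Extend $\mathcal L_\al$ to $\PP^1\times\Delta$ by means of its monomials. The extension to $S$ given by the stable map is then $\mathcal L_\al(\<\al,\be\>E)$.

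For any line bundle $\mathcal L$ on $\PP^1\times\Delta$ and any $k\in\mathbb Z$, a generator of $\det R\Gamma(\mathcal L)$ has order $-k(k+1)/2$ in $\det R\Gamma(S,\mathcal L(-kE))$. This follows by induction from $\chi(\cO_E(-kE))=k+1$. By \eqref{eq:h}, the function $\Theta_{I_0}$ therefore has order $h^\vee(\be,\be)$.

By the deformation theory of stable maps, the log canonical bundle is
$$\det R\Gamma(S,f^*T\B)^{-1}\otimes\det R\Gamma(S,T^{\log}),$$
where $T^{\log}$ is dual to the relative dualizing sheaf twisted by the marked points. If the tail is marked, then $T^{\log}$ is pulled back from $\PP^1$. Otherwise it is such a pullback twisted by $-E$. So $\Omega_{I_0}$ has order $\frac{h^\vee}2(\be,\be)+\<\rho,\be\>$ for a marked tail, and one less for an unmarked tail. Finally, $\varepsilon_0$ has order $-2\<\rho,\be\>$ for a tail at $0$ and order zero otherwise, and similarly for $\varepsilon_\infty$.

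Thus $\frac12\dv\sigma_{I_0}$ has multiplicity $\<\rho,\be\>-1$ for an unmarked tail, $\<\rho,\be\>$ for a tail at $p$, and $0$ for a tail at $0$ or $\infty$. The divisor $\Gamma^\bullet(\chi)$ has multiplicity $\<\chi,\be\>$ for a tail at the corresponding point, and $0$ otherwise. Adding up, we obtain \eqref{eq:weights}.
\end{proof}

\begin{Th}\label{th:unit}
The element $1=\bS_{w_\circ}(\hbar\rho)\in A_{\hbar\rho}$ is the unit of the quantum ring.
\end{Th}
\begin{proof}
A point $p$ with $\mu_p=\hbar\rho$ does not contribute to \eqref{eq:intrinsic}. By Propositions \ref{prop:weights} and \ref{prop:bir},
$$\<\varphi_1,1,\varphi_3,\varphi_4\>_d^{\la_1,\hbar\rho,\la_3,\la_4}=\<\varphi_1,\varphi_3,\varphi_4\>_d^{\la_1,\la_3,\la_4}.$$
By Theorem \ref{th:assoc}, this means $(\varphi_1*1)*\varphi_3=\varphi_1*\varphi_3$. Taking $\varphi_3=1$, we see that multiplication by $1$ is idempotent. It is also invertible, because its degree zero part is the identity.
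\end{proof}

Now let $x=w\tau_\ga$ and $y=w'\tau_{\ga'}$, and let $\la,\mu,\nu$ be independent. Put
\begin{equation}\label{eq:laI}
\la^I=\la+\ka\ga^*+\frac{\ka}{h^\vee}w^{-1}(\rho-\rho_I),\qquad
\nu^I=\nu+\ka\ga'^*+\frac{\ka}{h^\vee}w'^{-1}(\rho-\rho_I).
\end{equation}
Let $\Y_I$ be a good model of $Y_I(x,y)$ which is an $L_I$-variety. Weight it by \eqref{eq:intrinsic}, with the parameters $\la^I$, $\mu$, $-\nu^I$ at the points $0$, $1$, $\infty$. Let $\bS(C_x)$ and $\bS(C^y)$ be the elliptic Schubert classes of the two cells in $\B_I$, with the weights given by $c_0^{\la^I}$ and $c_\infty^{-\nu^I}$.

\begin{Prop}\label{prop:indep}
For any $I$ and any $\varphi\in H$, we have
$$\Ell\big(\Y_I;\ \pi_0^*\bS(C_x)\cdot\ev_1^*\varphi\cdot\pi_\infty^*\bS(C^y)\big)
=\<\bS_w(\la+\ka\ga^*),\varphi,\bS^{w'}(-\nu-\ka\ga'^*)\>_{\ga'-\ga}^{\la+\ka\ga^*,\,\mu,\,-\nu-\ka\ga'^*}.$$
\end{Prop}
\begin{proof}
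For $I=I_0$ this follows from Propositions \ref{prop:weights} and \ref{prop:bir}. We show that the left-hand side does not depend on $I$.

Let $Z$ and $Z'$ be Bott--Samelson resolutions for $C_x$ and $C^y$. By Kleiman's theorem, general translates of the strata of $Z\times Z'$ are transversal to the strata of $\Y_I$ over $\B_I\times\B_I$. The pairs of opposite Borel subgroups form a dense $L_I$-orbit, and $L_I$ acts on $\Y_I$. So no translation is needed. The fiber product $\mathcal Z_I$ is then a good model of $Y_\varnothing(x,y)$. By Lemma \ref{lem:fiber}, the left-hand side is $\Ell(\mathcal Z_I;\ev_1^*\varphi)$.

By Lemma \ref{lem:compare} and \eqref{eq:Ram}, the divisor $\dv\sigma_\varnothing$ on $\mathcal Z_I$ is the pullback of $\dv\sigma_I$. The divisor of $c_{0,j}$ is the sum of the pullbacks of $\Gamma^0_j$ and of the divisor of the Pl\"ucker coordinate on $Z$. The same holds at $\infty$. Hence the weights of $\mathcal Z_I$ are the coefficients of
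$$\frac\hbar2\dv\sigma_\varnothing+\frac{\ka}{2h^\vee}\dv\Theta_I+\dv\big(c_0^{\la^I}c_\infty^{-\nu^I}\big)+\Gamma^1(\mu-\hbar\rho).$$
By Lemma \ref{lem:compare} and \eqref{eq:laI}, this expression does not depend on $I$. For $I=I_0$ the weights are positive, so the common weight function never vanishes. When both cells are open, we have $\mathcal Z_I\to\Y_I$ birational, which shows that the weights of $\Y_I$ are nonzero too. Proposition \ref{prop:bir} completes the proof.
\end{proof}

\section{Quantum Billey Formula}\label{sec:Billey}

\subsection{The action of the affine Weyl group}
Fix $i\in\{0,\dots,r\}$. Call $x\in\Wa$ \emph{$i$-positive} if the root $b=x^{-1}\al_i$ satisfies $\bar b>0$. Exactly one of $x$ and $s_ix$ is $i$-positive. We use the recursion \eqref{eq:rec} as a definition.

\begin{Def}
Let $\R_i$ be the continuous involution of $A_\la$ which is semilinear with respect to the action of $\bar s_i$ on $\KK$, and which satisfies, for every $i$-positive $x$,
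\begin{equation}\label{eq:R}
\bS_{s_ix}(\la)=\F(z_{\al_i},\hbar)\,\R_i\bS_x(\la)+\F(-z_{\al_i},\la_{x^{-1}\al_i})\,\bS_x(\la).
\end{equation}
\end{Def}

\begin{Lemma}\label{lem:braid}
The $\R_i$ define a semilinear action $x\mapsto\R_x$ of $\Wa$ on $A_\la$. The subgroup $W$ fixes $1\in A_{\hbar\rho}$.
\end{Lemma}
\begin{proof}
Let $I\subsetneq\{0,\dots,r\}$. The roots $b\in\Phi_I$ such that $x^{-1}b$ has positive finite part form a positive system. So each coset $W_Ix$ contains a unique $x_0$ which is $i$-positive for all $i\in I$. For $u\in W_I$, send $\bS_{ux_0}(\la)$ to the Schubert class of $u$ in $\B_I$, with the dynamical parameter $b^\vee\mapsto\la_{x_0^{-1}b}$. This identifies the span of the coset with $H_T(\B_I)\otimes\KK$. By \eqref{eq:rec}, it takes $\R_i$ to the left action of $s_i$ for $i\in I$. All Coxeter relations follow. The last assertion is the case $I=I_0$.
\end{proof}

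Let $W$ act on the coefficients of each $A_\mu$ by its left action on $H$.

\begin{Th}\label{th:cov}
For $x\in\Wa$, $\psi\in A_\la$ and $\varphi\in A_\mu$, we have $\R_x(\psi*\varphi)=(\R_x\psi)*(\bar x\varphi)$.
\end{Th}
\begin{proof}
It suffices to treat $\R_i$. This operator commutes with $\zeta^\ga$, because $(\la-\ka\ga^*)_{\tau_{-\ga}b}=\la_b$. So we may assume that $\varphi$ is a constant series. Put $\nu=\la+\mu-\hbar\rho$. By \eqref{eq:dual}, the coefficient of $\bS_y(\nu)$ in $\bS_x(\la)*\varphi$ is the invariant in Proposition \ref{prop:indep}. We compute it with $I=\{i\}$, so that $\B_I=\PP^1$.

We claim that $\la^I$ is the same for $x$ and $s_ix$, and that
$$\<\la^I,\bar b^\vee\>=\la_b\qquad\text{for }b=x^{-1}\al_i.$$
For $i\neq0$ this holds because $\<\rho-\rho_I,\al_i^\vee\>=0$. For $i=0$ we have $\rho_I=-\vartheta/2$, so $\<\rho-\rho_I,\vartheta^\vee\>=h^\vee$. Moreover $s_0x=s_\vartheta w\,\tau_{\ga+w^{-1}\vartheta^\vee}$. Hence the last two terms of $\la^I$ change by $\ka w^{-1}\vartheta$ and $-\ka w^{-1}\vartheta$. The displayed equality follows from $\bar b=-w^{-1}\vartheta$ and $b=\bar b+(1-\<\bar b,\ga\>)\delta$. The same applies to $\nu^I$.

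Therefore a single weighted $L_I$-variety $\Y_I$ serves for all four pairs in $W_Ix\times W_Iy$. Define a map $M_\varphi$ of $H_T(\PP^1)\otimes\KK$ to itself by
$$(M_\varphi\chi,\chi')=\Ell(\Y_I;\ \pi_0^*\chi\cdot\ev_1^*\varphi\cdot\pi_\infty^*\chi').$$
Here $\nu$ is still independent of $\la$ and $\mu$. The three maps are $L_I$-equivariant, where $L_I$ acts on $\B$ through $t\mapsto1$. Hence
$$s_i\circ M_\varphi=M_{\bar s_i\varphi}\circ s_i.$$

Under the identification in the proof of Lemma \ref{lem:braid}, the claim shows that $\bS_x(\la)$ corresponds to $\bS(C_x)$. By \eqref{eq:dual}, the two classes $\bS(C^y)$ form the basis dual to the one corresponding to the $\bS_y(\nu)$. So the matrix entries of $M_\varphi$ in these bases are the invariants in Proposition \ref{prop:indep}. They are regular at $\nu=\la+\mu-\hbar\rho$, where they form a block of the matrix of $\psi\mapsto\psi*\varphi$. Since $s_i$ corresponds to $\R_i$, the theorem follows.
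\end{proof}

\subsection{Seidel elements}
Put $\bU_\ga=\R_{\tau_\ga}(1)\in A_{\hbar\rho}$. We rescale the Schubert basis by a finite product over real affine roots:
\begin{equation}\label{eq:rescale}
\widehat\bS_x(\la)=\bS_x(\la)\prod_{\bar b>0}\F(\la_b,\hbar)^{[xb>0]-[b>0]}.
\end{equation}
Here a bracket is $1$ if the statement in it holds, and $0$ otherwise. The factors are finite and nonzero by our assumption on $\hbar$.

\begin{Th}\label{th:Billey}
We have $\bU_\ga*\varphi=\R_{\tau_\ga}\varphi$ for all $\varphi$. Consequently $\bU_\ga*\bU_{\ga'}=\bU_{\ga+\ga'}$, and formula \eqref{eq:Billey} holds.
\end{Th}
\begin{proof}
The first assertion is Theorem \ref{th:cov} for $x=\tau_\ga$ and $\psi=1$, together with Theorem \ref{th:unit}. Next, solve \eqref{eq:R} for $\R_i\bS_x$ and $\R_i\bS_{s_ix}$, using $\R_i^2=1$ and the classical identity $\F(x,y)\F(x,-y)=\wp(x)-\wp(y)$. For an $i$-positive $x$, with $c=\la_{x^{-1}\al_i}$ and $z=z_{\al_i}$, we get
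$$\R_i\bS_x=\sP(c,z)\,\bS_x+\frac{1}{\F(z,\hbar)}\,\bS_{s_ix},\qquad
\R_i\bS_{s_ix}=\sP(-c,z)\,\bS_{s_ix}+\frac{\F(c,\hbar)\F(-c,\hbar)}{\F(z,\hbar)}\,\bS_x.$$
The factor in \eqref{eq:rescale} for $x$ is $\F(c,\hbar)$ times the factor for $s_ix$. So for every $x\in\Wa$,
$$\R_i\widehat\bS_x=\sP(\la_{x^{-1}\al_i},z_{\al_i})\,\widehat\bS_x+\sQ(\la_{x^{-1}\al_i},z_{\al_i})\,\widehat\bS_{s_ix}.$$
Expanding $\R_{i_1}\cdots\R_{i_\ell}\widehat\bS_x$, as in \cite[Section 4]{LXZ}, gives \eqref{eq:Billey}.
\end{proof}

\section{Elliptic Peterson Theorem}\label{sec:Peterson}

The $T$-fixed points of the affine Grassmannian are indexed by $\Wa/W=\check Q$. Its localized equivariant homology is $\mathcal P=\bigoplus_\ga\KK\,[\tau_\ga W]$, and the Pontryagin product is the product of the group algebra of $\check Q$. The group $\Wa$ acts on $\mathcal P$ by $x(g\,[yW])=\bar x(g)\,[xyW]$.

Let $\Wa^0$ be the set of minimal representatives of $\Wa/W$, and let $x=s_{i_1}\cdots s_{i_\ell}\in\Wa^0$ be a reduced word. Give the $j$-th boundary divisor of its Bott--Samelson variety the weight
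$$a_j=(-\hbar\rho)_{s_{i_\ell}\cdots s_{i_{j+1}}\al_{i_j}}.$$
This dynamical parameter takes the value $-\hbar$ on the finite simple coroots. So it is the general parabolic parameter in the sense of \cite{KRW,LXZ}. Let $\Xi_x\in\mathcal P$ be the direct image of the elliptic class. By localization,
\begin{equation}\label{eq:Xi}
\Xi_x=\sum_{J\subseteq\{1,\dots,\ell\}}[s_{i_1}^{\epsilon_1}\cdots s_{i_\ell}^{\epsilon_\ell}W]
\prod_{j=1}^\ell\begin{cases}\F(z_{\be_j^J},\hbar),&j\in J,\\ \F(-z_{\be_j^J},a_j),&j\notin J,\end{cases}
\qquad \be_j^J=s_{i_1}^{\epsilon_1}\cdots s_{i_{j-1}}^{\epsilon_{j-1}}\al_{i_j}.
\end{equation}
Equivalently, $\Xi_\id=[W]$, and for $x<s_ix$ in $\Wa^0$ we have
\begin{equation}\label{eq:Xirec}
\Xi_{s_ix}=\F(z_{\al_i},\hbar)\,s_i\Xi_x+\F(-z_{\al_i},(-\hbar\rho)_{x^{-1}\al_i})\,\Xi_x.
\end{equation}
By triangularity, these classes form a basis of $\mathcal P$. The next theorem also shows that they do not depend on the reduced words.

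\begin{Th}\label{th:Peterson}
The $\KK$-linear map $\Upsilon:\mathcal P\to A_{\hbar\rho}$ with $\Upsilon([\tau_\ga W])=\bU_\ga$ is an injective ring homomorphism, and
$$\Upsilon(\Xi_x)=\bS_{xw_\circ}(\hbar\rho)\qquad\text{for all }x\in\Wa^0.$$
\end{Th}
\begin{proof}
The map is a homomorphism by Theorem \ref{th:Billey}. Since $W$ fixes $1$, we have $\Upsilon([xW])=\R_x(1)$. So $\Upsilon$ is $\Wa$-equivariant.

We prove the formula by induction on the length. For $x=\id$ both sides are $1$. Let $x<s_ix$ lie in $\Wa^0$, and put $b=x^{-1}\al_i$. This is a positive root, and $s_ix$ makes it negative. An element of $\Wa^0$ keeps every root $\al+n\delta$ with $\al>0$ and $n\geq0$ positive. Hence $\bar b<0$, which means that $xw_\circ$ is $i$-positive. Moreover $(\hbar\rho)_{w_\circ b}=(-\hbar\rho)_b$. So $\Upsilon$ takes \eqref{eq:Xirec} to \eqref{eq:R} for the element $xw_\circ$. This completes the induction. Finally, $\Upsilon$ is injective because it takes a basis to a linearly independent set.
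\end{proof}

\begin{Coro}\label{coro:all}
Let $\ga_1,\ga_2\in\check Q$ be regular antidominant, and let $y=w\tau_{\ga_1+\ga_2+d}\,w_\circ$. Then
$$N_{u,v}^{w,d}(\hbar\rho+\ka\ga_1^*,\ \hbar\rho+\ka\ga_2^*)$$
is the coefficient of $\Xi_y$ in $\Xi_{u\tau_{\ga_1}w_\circ}\cdot\Xi_{v\tau_{\ga_2}w_\circ}$ if $y\in\Wa^0$, and it is zero otherwise. These values determine the function $N_{u,v}^{w,d}(\la,\mu)$.
\end{Coro}
\begin{proof}
The elements $u\tau_{\ga_1}w_\circ$ and $v\tau_{\ga_2}w_\circ$ lie in $\Wa^0$, so the first assertion follows from Theorem \ref{th:Peterson}.

Each Taylor coefficient of $N_{u,v}^{w,d}$ in $z$ is an entire function of $(\hbar,\ka,\la,\mu)$ divided by a known product of theta functions. The first assertion gives the numerator on the planes $\la=\hbar\rho+\ka\ga_1^*$, $\mu=\hbar\rho+\ka\ga_2^*$. These planes pass through the origin, and their union is Zariski dense. So they determine every homogeneous component of the numerator.
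\end{proof}

\begin{Rmk}
If only one of the two parameters has the special form above, then \eqref{eq:Xi} and \eqref{eq:Billey} still express $N_{u,v}^{w,d}$ as a finite sum over pairs of subwords. This includes the case $d=0$, that is, the structure constants of the classes in \cite{LXZ}. These sums have cancellations, and we make no claim of positivity.
\end{Rmk}

\begin{Eg}
Let $G=\operatorname{SL}_2$ and $z=z_{\al_1}$. We identify dynamical parameters with their values on $\al_1^\vee$. We compute the terms of degree one in the square of the point class. Put $\nu=\hbar-\la-\mu-2\ka$ and $\mathsf Z=\theta'/\theta$.

The maps of degree one sending $0$ to the base point are $t\mapsto[a+bt:ct]$. Blow up the point $a+b=c=0$ of this projective plane. The lines $a=0$, $b=0$, $c=0$ and the exceptional curve have the weights $\la+\ka$, $\nu$, $\ka$ and $\mu+\ka$. The fiber of $\ev_1$ over the base point is the line $c=0$. Integrating over the line $b=0$ and over the whole surface, respectively, we get
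$$N_{\id,\id}^{s_1,1}=\frac{\F(-z,\nu+\ka)}{\F(-z,\hbar)},\qquad
N_{\id,\id}^{\id,1}=\frac{\F(-z,\ka)}{\F(-z,\hbar)}\big(\mathsf Z(\la+\ka)+\mathsf Z(\mu+\ka)+\mathsf Z(\nu)-\mathsf Z(\hbar)\big).$$
On the affine side, put $c_n=\hbar-n\ka$. By \eqref{eq:Xirec}, the coefficients of $\Xi_{s_1s_0}$ and $\Xi_{s_0}$ in $\Xi_{s_0}^2$ are
$$-\frac{\F(z,c_3)}{\F(-z,\hbar)},\qquad
\frac{\F(-z,\hbar)\F(z,c_1)-\F(z,c_2)\F(-z,c_1)}{\F(-z,\hbar)}.$$
They agree with the previous expressions at $\la=\mu=c_2$, as Corollary \ref{coro:all} asserts. For the second coefficient, use
$\F(z,a)\F(z,b)=\F(z,a+b)\big(\mathsf Z(z)+\mathsf Z(a)+\mathsf Z(b)-\mathsf Z(z+a+b)\big)$.
\end{Eg}

\appendix
\section{Limit to Quantum $K$-theory}\label{sec:K}

Let $\cO_w$ be the structure sheaf of the closure of $BwB/B$. The dual basis of $K_T(\B)$ consists of the ideal sheaves $\mathcal I^w$ of the boundaries in the opposite Schubert varieties \cite{Bri}. Let $\partial\subset\Mb_{0,3}(\B,d)$ be the union of the divisors whose tail carries the third marked point. In equivariant quantum $K$-theory, the coefficient of $\zeta^d\cO_w$ in $\cO_u*\cO_v$ is an alternating sum over chains of rational curves \cite{Gi2}, \cite[Section 5]{BM}. By inclusion-exclusion over the components of $\partial$, it equals
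\begin{equation}\label{eq:QK}
\chi\big(\Mb_{0,3}(\B,d),\ \cO(-\partial)\otimes\ev_1^*\cO_u\otimes\ev_2^*\cO_v\otimes\ev_3^*\mathcal I^w\big).
\end{equation}

\begin{Th}\label{th:K}
Fix $d$. Let $M>0$ be large enough, and then let $\epsilon>0$ be small enough. Put
$$(\hbar,\ka,\la,\mu)=-\epsilon\log q\cdot(1,1,M\rho,M\rho).$$
As $q\to0^+$, the series $N_{u,v}^{w,d}(\la,\mu)$ tends coefficientwise to the Chern character of \eqref{eq:QK}.
\end{Th}
\begin{proof}
Every weight has the form $a=-\epsilon a_0\log q$ with $a_0$ real. For large $M$, we have $a_0<0$ on the components of $\partial$ and on the boundary divisors which define $\bS^w(-\nu_d)$. All other weights have $a_0>0$. For small $\epsilon$, the product formula for $\theta$ gives
$$\F(x,a)\to\frac{1}{1-e^{-x}}\quad\text{if }a_0>0,\qquad
\F(x,a)\to\frac{e^{-x}}{1-e^{-x}}\quad\text{if }a_0<0.$$
It also gives $e^{m'a}\F(x+m'\log q,a)\to0$ for $0<m'<1$.

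Stabilizers act faithfully on tangent spaces. So only the components of $\X^{(2)}$ on which the second automorphism is trivial survive in \eqref{eq:ell}. On them we obtain the integrand of the orbifold Riemann--Roch theorem for $\cO(-\sum_{a_0<0}D_k)$.

The derived direct images of $\cO$ and of $\cO(-\partial Z_w)$ under a Bott--Samelson resolution are the structure sheaf and the boundary ideal \cite[Section 2.2]{Bri}. Hence the three insertions tend to the Chern characters of $\cO_u$, $\cO_v$ and $\mathcal I^w$. The blow-ups made in Section \ref{sec:product} are transversal to $\partial$, and they do not change the Euler characteristic. This gives \eqref{eq:QK}.
\end{proof}

\end{document}
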